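# Hilbert schemes of points on threefolds are non-reduced

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible component of the Hilbert scheme of points on a smooth threefold, other than the smoothable component, is generically non-reduced. Consequently $\mathrm{Hilb}^n(\mathbb A^3)$ is non-reduced for all $n\ge 78$. This answers Problem I of Jelisiejew's list and settles Fogarty's question on reducedness in the last open dimension. The theorem also holds for Quot schemes and for the scheme of commuting triples of matrices, in every characteristic. We prove an analogue for nested Hilbert schemes of surfaces, and show that three steps suffice for reducibility and non-reducedness.

## 1. Introduction

We work over an algebraically closed field $k$ of any characteristic. Points are closed points, and varieties are reduced. Let $\mathcal X$ be a smooth irreducible quasi-projective threefold, and let $\mathcal M$ be one of the following:

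- the Hilbert scheme $\mathrm{Hilb}^n(\mathcal X)$;
- the Quot scheme of length $n$ quotients of $\mathcal O_{\mathcal X}^{\oplus r}$;
- the scheme $C_n$ of triples $(X,Y,Z)$ of $n\times n$ matrices, defined by the entries of the three commutators.

Each point of $\mathcal M$ determines a module of length $n$. For $C_n$, its support is the set of joint eigenvalues. The modules with $n$ support points form a smooth irreducible open subset. Its closure $\mathcal M^{\rm pr}$ is the *principal*, or *smoothable*, component. It has dimension $3n$, $(r+2)n$ or $n^2+2n$, respectively.

### Previous results

Fogarty [Fo] proved that Hilbert schemes of points on smooth surfaces are smooth. He asked whether they are irreducible and reduced in higher dimension. Iarrobino [Ia72] disproved irreducibility. In characteristic zero, $\mathrm{Hilb}^n(\mathbb A^3)$ is known to be irreducible for $n\le 11$ [DJNT] and reducible for $n\ge78$ [Ia84]. The scheme $C_n$ is reducible for $n\ge 29$ [Gu, HO, NS].

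Non-reducedness was proved for $\mathbb A^{16}$ by Jelisiejew [Je20], for $13$ points on $\mathbb A^6$ by Szachniewicz [Sz], and for at least $21$ points on $\mathbb A^4$ by Jelisiejew [Je24]. Jelisiejew and Šivic [JS] proved it for four commuting matrices.

Dimension three remained open. Whether $\mathrm{Hilb}^n(\mathbb A^3)$ is non-reduced for some $n$ is Problem I of [Je23], and it is listed as open in the 2026 update of that survey. One obstacle is that no non-smoothable component is known explicitly. Šivic [Ši] notes that the large tangent spaces in examples suggest that all such components might be generically non-reduced. We prove that they are.

### New results

**Theorem 1.** *Let $W\neq\mathcal M^{\rm pr}$ be an irreducible component of $\mathcal M$, and put $\varepsilon=\dim W-\dim\mathcal M^{\rm pr}$. At every point $\xi\in W$,*
$$\dim T_\xi\mathcal M\ \ge\ \dim W+\max\Big\{1,\ \frac{2\varepsilon}{n}-1\Big\}.$$
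*In particular, $W$ is generically non-reduced.*

**Corollary 2.**

1. *Every smooth point of $\mathcal M$ lies on $\mathcal M^{\rm pr}$. The scheme $\mathcal M$ is generically reduced if and only if it is irreducible.*
2. *$\mathrm{Hilb}^n(\mathcal X)$ has a generically non-reduced component for every $n\ge78$. So does $C_n$ for every $n\ge29$.*
3. *For all large $n$, $\mathrm{Hilb}^n(\mathcal X)$ has a component $W$ along which all tangent spaces have dimension at least $\dim W+n^{1/3}$.*

Now let $S$ be a smooth irreducible quasi-projective surface, and let $\mathbf n=(n_1<\dots<n_r)$ be positive integers. The nested Hilbert scheme $\mathrm{Hilb}^{\mathbf n}(S)$ parametrizes chains of subschemes of these lengths. Its smoothable component has dimension $2n_r$.

Over $\mathbb C$, this scheme is irreducible for $r\le2$ [Fo, GRS]. Reducible examples with $r=4$ and generically non-reduced examples with $r=5$ are given in [GGGL], where irreducibility for $r=3$ is left open.

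**Theorem 3.** *Every non-smoothable component of $\mathrm{Hilb}^{\mathbf n}(S)$ is generically non-reduced. Such a component exists whenever*
$$r\ge3,\qquad n_1\ge1008,\qquad n_2-n_1\ge288,\qquad n_3-n_2\ge324.$$

### Method and credit

Parts of our argument resemble the method that Chen and Lu [CL, §§2–4] use for modules over the quantum plane. They split a module into summands with separated spectra, following Crawley-Boevey and Schröer [CS]. They then fix one matrix in Jordan form. The other becomes a layered block matrix, whose spectrum is determined by its leading blocks.

We split a commuting triple by support and fix $Z$. The leading layers of $X$ and $Y$ give two commuting *pairs*, on $\operatorname{coker}Z$ and on $\ker Z$. Nilpotency of the leading blocks, in the block description of [CL], gives an upper bound on how much these pairs can move (Lemma 4).

The new ingredient is a lower bound that comes from duality (Lemma 5). It is modelled on the principle that restriction from a threefold to an anticanonical surface has Lagrangian image, due to Tyurin and to Donaldson and Thomas [DT]. On a generically reduced non-principal component, the two bounds contradict each other.

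We use one classical theorem repeatedly.

**(MT)** [MT, Ge] *The variety of pairs of commuting $n\times n$ matrices is irreducible of dimension $n^2+n$. In particular, pairs with $n$ distinct joint eigenvalues are dense in it.*

## 2. Koszul complexes and commuting pairs

Let $t=(t_1,\dots,t_m)$ be commuting operators on a finite-dimensional space $N$. The Koszul complex is
$$K(t;N)=\textstyle\bigwedge(e_1,\dots,e_m)\otimes N,\qquad d=\sum_i (e_i\wedge\,\cdot\,)\otimes t_i .$$
Write $H^i(t;N)$ for its cohomology. We use three standard facts.

**(K1)** Each $t_j$ acts as zero on $H^i(t;N)$.

**(K2)** Let $u$ be a further commuting operator, with exterior generator $e$. There is an exact sequence
$$0\to H^{i-1}(t;N)/uH^{i-1}(t;N)\to H^i(t,u;N)\to\ker\big(u\mid H^i(t;N)\big)\to0,$$
whose first map is $[\omega]\mapsto[\omega\wedge e]$.

**(K3)** The wedge product gives an isomorphism $H^i(t;N)^*\cong H^{m-i}(t^*;N^*)$, natural in $N$. Changing the signs of some of the operators gives an isomorphic complex.

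Let $X,Y$ be commuting operators on a space $P$, so that $P$ is a $k[x,y]$-module. Put
$$\operatorname{end}(P)=\dim\operatorname{End}_{k[x,y]}(P),\qquad H(P)=H^1(\operatorname{ad}X,\operatorname{ad}Y;\operatorname{End}_kP).$$
The $1$-cocycles are the tangent vectors at $(X,Y)$ to the scheme of commuting pairs. The $1$-coboundaries are the infinitesimal conjugations.

The trace form and (K3) give $\dim H^2=\dim H^0=\operatorname{end}(P)$. The Euler characteristic of the complex is zero, so
$$\dim H(P)=2\operatorname{end}(P).\tag{1}$$

The next lemma is the leading-block argument. The dimension count in its proof is also familiar from the study of nilpotent commuting varieties [Ba].

**Lemma 4.** *Let $\Gamma$ be an irreducible variety. Let $\varphi:\Gamma\to(\operatorname{End}_kP)^2$ be a morphism whose values $(X_t,Y_t)$ are commuting nilpotent pairs, and let $P_t$ be the corresponding modules. For all $t$ in a dense open subset of $\Gamma$, the image of $T_t\Gamma\to H(P_t)$ has dimension at most*
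$$\operatorname{end}(P_t)-\dim\ker X_t .$$

*Proof.* Put $m=\dim P$. After shrinking $\Gamma$, we may assume that $X_t$ has constant Jordan type, with $m_i$ blocks of size $i$. Put $\mu=\sum m_i=\dim\ker X_t$.

Fix $X$ of this type, and let $\mathfrak z$ be its centralizer in $\operatorname{End}_kP$. Taking leading diagonal blocks gives a surjective algebra homomorphism
$$\mathfrak z\to\prod_iM_{m_i}(k)$$
with nilpotent kernel. An element of $\mathfrak z$ is therefore nilpotent exactly when its image is. Nilpotent matrices have codimension $m_i$ in $M_{m_i}(k)$, so nilpotent elements have codimension $\mu$ in $\mathfrak z$.

The orbit of $X$ has dimension $m^2-\dim\mathfrak z$. Hence the commuting nilpotent pairs whose first member has this Jordan type form a set of dimension $m^2-\mu$.

Let $\Sigma$ be the closure of $\mathrm{GL}(P)\cdot\varphi(\Gamma)$, with its reduced structure. It is irreducible of dimension at most $m^2-\mu$. Its smooth locus is open, dense and stable under conjugation, so it contains $\varphi(t)$ for general $t$.

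For such $t$, the space $T_{\varphi(t)}\Sigma$ has dimension at most $m^2-\mu$. It contains $d\varphi(T_t\Gamma)$. It also contains the space of coboundaries, which has dimension $m^2-\operatorname{end}(P_t)$. Subtracting gives the bound. ∎

## 3. Restricting a deformation to the kernel and cokernel

Let $V=k^n$ and $\mathfrak g=\operatorname{End}_kV$. Fix $\xi=(X,Y,Z)\in C_n$, and put
$$T=T_\xi C_n,\qquad B=\{([X,A],[Y,A],[Z,A]):A\in\mathfrak g\}\subset T.$$
The spaces $P=\operatorname{coker}Z$ and $Q=\ker Z$ are $k[x,y]$-modules through $X$ and $Y$.

If $(\dot X,\dot Y,0)\in T$, then $\dot X$ and $\dot Y$ commute with $Z$. They induce first-order deformations of the pairs on $P$ and $Q$, and so define a class
$$\pi(\dot X,\dot Y,0)\in H(P)\oplus H(Q).$$

**Lemma 5.** *Let $E\subset T$ be a subspace consisting of vectors of the form $(\dot X,\dot Y,0)$. Then*
$$\dim\pi(E)\ \ge\ \operatorname{end}(P)+\operatorname{end}(Q)-\operatorname{codim}_T(E+B).$$

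*Proof.* Consider the following four commuting operators on $\mathfrak g$:
$$a=\operatorname{ad}X,\qquad b=\operatorname{ad}Y,\qquad \lambda(A)=ZA,\qquad \rho(A)=AZ.$$
Let $D=K(a,b,\lambda,\rho;\mathfrak g)$, with exterior generators $e_1,e_2,f,g$. Put $\mathcal H=H^2(D)$.

The complex $D$ is a double complex. We let $D^{p,q}$ be the part of degree $p$ in $e_1,e_2$ and degree $q$ in $f,g$. With respect to the trace form on $\mathfrak g$,
$$a^*=-a,\qquad b^*=-b,\qquad \lambda^*=\rho,\qquad\rho^*=\lambda.\tag{2}$$

*Step 1: the image of $T$ is half of $\mathcal H$.* Put $c=\lambda-\rho=\operatorname{ad}Z$ and $M^i=H^i(a,b,c;\mathfrak g)$. Linearizing the commutator equations shows that $M^1=T/B$. The differential of $D$ can be rewritten as
$$d=e_1a+e_2b+fc+(f+g)\rho .$$
So (K2) gives an exact sequence
$$0\to M^1/\rho M^1\to\mathcal H\to\ker(\rho\mid M^2)\to0 .$$

By (K3) and (2), $M^2$ is dual to $M^1$, and $\rho$ on $M^2$ is the transpose of $\lambda$ on $M^1$. By (K1), $\lambda=\rho$ on $M^1$. The two outer terms of the sequence therefore have the same dimension.

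Thus the map
$$\theta:T\to\mathcal H,\qquad(\dot X,\dot Y,\dot Z)\mapsto\big[(e_1\dot X+e_2\dot Y+f\dot Z)\wedge(f+g)\big]$$
vanishes on $B$ and satisfies
$$\dim\theta(T)=\tfrac12\dim\mathcal H.\tag{3}$$

*Step 2: the outer pieces of a filtration have equal dimension.* Let $F^pD=\bigoplus_{p'\ge p}D^{p',\bullet}$, and let $F^p\subset\mathcal H$ be the image of $H^2(F^pD)$. Then $\mathcal H\supset F^1\supset F^2$.

Let $\sigma$ be the automorphism of the exterior algebra that negates $e_1,e_2$ and exchanges $f,g$. Define
$$\langle\alpha\otimes A,\ \beta\otimes A'\rangle=(\alpha\wedge\sigma\beta)_{\rm top}\cdot\operatorname{tr}(AA'),$$
where "top" denotes the coefficient of $e_1\wedge e_2\wedge f\wedge g$. This pairs $D^{p,q}$ perfectly with $D^{2-p,2-q}$. By (2),
$$\langle d\omega,\eta\rangle=(-1)^{\deg\omega}\langle\omega,d\eta\rangle .$$

Under this pairing, the projection $D\to D/F^1D$ is the transpose of the inclusion $F^2D\to D$. The induced maps on $H^2$ therefore have equal rank. The first has kernel $F^1$, and the second has image $F^2$. Hence
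$$\dim\mathcal H/F^1=\dim F^2 .\tag{4}$$

*Step 3: the middle piece.* The spectral sequence of this filtration has
$$E_2^{p,q}=H^p\big(a,b;\,H^q(\lambda,\rho;\mathfrak g)\big).$$
Only the columns $p=0,1,2$ occur. So no differential $d_j$ with $j\ge2$ enters or leaves the column $p=1$, and $F^1/F^2=E_2^{1,1}$.

An element $fA+gA'$ is a cocycle of $K(\lambda,\rho;\mathfrak g)$ exactly when $AZ=ZA'$. It is a coboundary exactly when $(A,A')=(ZG,GZ)$ for some $G\in\mathfrak g$. Thus $H^1(\lambda,\rho;\mathfrak g)$ is the space of chain endomorphisms of the complex $V\xrightarrow{Z}V$, modulo homotopy.

A complex of vector spaces is homotopy equivalent to its cohomology. Letting $A$ act on $P$ and $A'$ on $Q$ therefore gives an isomorphism
$$H^1(\lambda,\rho;\mathfrak g)\cong\operatorname{End}_kP\oplus\operatorname{End}_kQ,$$
which commutes with $a$ and $b$. Consequently
$$F^1/F^2\cong H(P)\oplus H(Q).\tag{5}$$

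*Step 4: conclusion.* Equations (1), (3), (4) and (5) give
$$\dim\theta(T)=\dim F^2+\operatorname{end}(P)+\operatorname{end}(Q).$$
For $v=(\dot X,\dot Y,0)\in E$, the class $\theta(v)$ is represented by
$$e_1\wedge(f\dot X+g\dot X)+e_2\wedge(f\dot Y+g\dot Y)\in D^{1,1}.$$
So $\theta(v)$ lies in $F^1$, and its image under (5) is $\pi(v)$. Since $\theta(B)=0$, we obtain
$$\dim\pi(E)\ \ge\ \dim\theta(E)-\dim F^2\ \ge\ \dim\theta(T)-\operatorname{codim}_T(E+B)-\dim F^2 .$$
This is the required bound. ∎

## 4. Tangent spaces along nilpotent families

For a nilpotent commuting triple $\xi=(X,Y,Z)$, put
$$\mu(\xi)=\dim V/(XV+ZV),\qquad \mu'(\xi)=\dim(\ker X\cap\ker Z).$$
By Nakayama's lemma, these are the minimal numbers of generators of $V$ and of $V^*$ as $k[x,z]$-modules.

**Proposition 6.** *Let $U\subset C_n$ be a non-empty, locally closed, $\mathrm{GL}_n$-stable set of nilpotent triples. Then some $\xi\in U$ satisfies*
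$$\dim T_\xi C_n\ \ge\ \dim U+\mu(\xi)+\mu'(\xi).$$

*Proof.* There are finitely many nilpotent orbits. Without changing $\dim U$, we may therefore assume that the third matrices of all triples in $U$ lie in one orbit $\mathcal O$. Fix $Z\in\mathcal O$.

The fibres of $U\to\mathcal O$ are all conjugate. So the fibre over $Z$ has an irreducible component $\Gamma$ of dimension $\dim U-\dim\mathcal O$. Give $\Gamma$ its reduced structure. The spaces $P=\operatorname{coker}Z$ and $Q=\ker Z$ are constant along $\Gamma$, and each carries a family of commuting nilpotent pairs parametrized by $\Gamma$.

Choose $\xi\in\Gamma$ at which Lemma 4 applies to both families, and put $E=T_\xi\Gamma$. Every vector in $E$ has third coordinate zero. The kernel of $X$ on $P$ has dimension $\mu(\xi)$, and its kernel on $Q$ has dimension $\mu'(\xi)$. Lemma 4 gives
$$\dim\pi(E)\le\operatorname{end}(P)+\operatorname{end}(Q)-\mu(\xi)-\mu'(\xi).$$
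Comparing this with Lemma 5, we find
$$\operatorname{codim}_T(E+B)\ge\mu(\xi)+\mu'(\xi).$$

Projection to the third coordinate kills $E$ and maps $B$ onto $[Z,\mathfrak g]$. The latter has dimension $\dim\mathcal O$, because the stabilizer of $Z$ is open in its centralizer algebra. Hence
$$\dim(E+B)\ge\dim\Gamma+\dim\mathcal O=\dim U.$$
Adding the last two inequalities proves the proposition. ∎

## 5. Proof of Theorem 1

For a point $\xi\in\mathcal M$, put
$$\delta(\xi)=\dim T_\xi\mathcal M-\dim_\xi\mathcal M,\qquad\varepsilon(\xi)=\dim_\xi\mathcal M-\dim\mathcal M^{\rm pr}.$$
Always $\delta(\xi)\ge0$.

The number of support points is lower semicontinuous on $\mathcal M$. Call $\xi$ *unsplittable* if this number is constant near $\xi$. Call it *elementary* if it is unsplittable and has one support point.

We will show that every unsplittable point with fewer than $n$ support points satisfies
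$$\delta(\xi)\ge\max\{1,\ 2\varepsilon(\xi)/n-1\}.\tag{6}$$

This implies Theorem 1. A general point of a component $W\ne\mathcal M^{\rm pr}$ lies on no other component, is unsplittable, and has fewer than $n$ support points. So the bound of Theorem 1 holds at general points of $W$. It then holds on all of $W$ by upper semicontinuity of tangent dimension. Finally, a generically reduced component would contain a smooth point of $\mathcal M$, which the bound excludes.

### 5.1. Elementary points of $C_n$

Let $\xi\in C_n$ be elementary, with $n\ge2$. Choose a component $W$ through $\xi$ of dimension $\dim_\xi C_n$. Let $\Omega\subset W$ be the set of elementary points $\eta$ with $\dim T_\eta C_n\le\dim T_\xi C_n$.

The set $\Omega$ is non-empty and open in $W$. It is stable under conjugation and under adding scalar matrices. Let $U\subset\Omega$ be the subset of nilpotent triples. Adding scalars gives a bijective morphism $\mathbb A^3\times U\to\Omega$, so $\dim U=\dim W-3$. By Proposition 6, some $\eta=(X,Y,Z)\in U$ satisfies
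$$\delta(\xi)\ge\mu(\eta)+\mu'(\eta)-3.\tag{7}$$

We claim that $\mu(\eta)\ge2$ and $\mu'(\eta)\ge2$. Otherwise $V$ or $V^*$ is a cyclic $k[x,z]$-module. Since $Y$ commutes with $X$ and $Z$, we then have $Y=p(X,Z)$ for some polynomial $p$. By (MT), the triples
$$(X',\,p(X',Z'),\,Z')\qquad\text{with }[X',Z']=0$$
form an irreducible family through $\eta$ whose general member has $n$ joint eigenvalues. This is impossible because $\eta$ is elementary. The claim follows, and (7) gives $\delta(\xi)\ge1$.

Next, project $W$ to the variety of commuting pairs by forgetting the second matrix. By (MT), the fibre through $\eta$ has dimension at least
$$\dim W-(n^2+n)=n+\varepsilon(\xi).$$
This fibre is contained in $\operatorname{End}_{k[x,z]}(V)$. An endomorphism is determined by its values on generators of $V$, or by the values of its transpose on generators of $V^*$. So this algebra has dimension at most $n\min\{\mu(\eta),\mu'(\eta)\}$.

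Both $\mu(\eta)$ and $\mu'(\eta)$ are therefore at least $1+\varepsilon(\xi)/n$. Together with (7), this proves (6) for $\xi$.

### 5.2. Splitting by support

Let $\xi\in C_n$ have $s$ support points. After conjugation, write $\xi=\xi_1\oplus\dots\oplus\xi_s$, where each $\xi_i\in C_{n_i}$ has one support point. Consider
$$\Phi:\mathrm{GL}_n\times\prod_iC_{n_i}\to C_n,\qquad(h,\eta_1,\dots,\eta_s)\mapsto h(\eta_1\oplus\dots\oplus\eta_s)h^{-1}.$$

The morphism $\Phi$ is smooth of relative dimension $\sum n_i^2$ at $(1,\xi_1,\dots,\xi_s)$. To see this, let $R$ be a local Artinian $k$-algebra with residue field $k$. A lift of $\xi$ to $R$ makes $R^n$ an $R[x,y,z]$-module of finite length. This module splits by support, compatibly with base change, and the summands are free over $R$.

A preimage under $\Phi$ lifting the base point is the same as a choice of bases of these summands lifting the standard bases. Such bases lift along surjections of Artinian rings, which proves smoothness. Over the dual numbers they depend on $\sum n_i^2$ parameters, which gives the relative dimension.

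It follows that
$$\delta(\xi)=\sum_i\delta(\xi_i),\qquad\varepsilon(\xi)=\sum_i\varepsilon(\xi_i).$$

Now suppose that $\xi$ is unsplittable and $s<n$. Each $\xi_i$ is elementary, since splitting its support would increase the number of support points of $\xi$. Some $n_i$ is at least $2$, so $\delta(\xi)\ge1$ by §5.1.

If $\varepsilon(\xi)\le0$, this is already (6). Otherwise choose $i$ with $\varepsilon(\xi_i)/n_i\ge\varepsilon(\xi)/n>0$. Then $n_i\ge2$, since $\varepsilon=0$ on $C_1=\mathbb A^3$. Applying §5.1 to $\xi_i$ gives $\delta(\xi)\ge2\varepsilon(\xi)/n-1$. This proves (6) for $C_n$.

### 5.3. Hilbert and Quot schemes

The Hilbert scheme is the case $r=1$ of the Quot scheme. First let $\mathcal X=\mathbb A^3$. Consider the open subscheme of $C_n\times V^r$ on which the $r$ vectors generate $V$ as a module. It is smooth over $C_n$, and it is a principal $\mathrm{GL}_n$-bundle over the Quot scheme [JS, Proposition 3.7].

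Both projections are open and preserve the number of support points. Corresponding points of $C_n$ and of the Quot scheme have the same $\delta$ and $\varepsilon$. So (6) holds for $\mathbb A^3$.

For general $\mathcal X$, fix a point $\xi$. On a neighbourhood of its support, choose an étale map $u$ to $\mathbb A^3$ that is injective on the support. Such a map exists because values and differentials of functions can be prescribed at finitely many points.

Near $\xi$, push-forward along $u$ defines a morphism to the Quot scheme of $\mathbb A^3$ that preserves the number of support points. This morphism is étale, because $u$ identifies the completed local rings at the support points. So (6) holds for $\mathcal X$, and Theorem 1 is proved. ∎

## 6. Proof of Corollary 2

Part 1 follows directly from Theorem 1. Part 2 then follows from the known reducibility results. We repeat the classical dimension counts to show that they hold in every characteristic.

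*The Hilbert scheme* [Ia84]. Let $N_j$ be the dual of the space of forms of degree $j$ in $x,y,z$. The polynomial ring acts on $\bigoplus N_j$ by contraction. Choose:

- a $5$-dimensional subspace $A\subset N_7$ whose contractions by $x,y,z$ span a $15$-dimensional space;
- a $17$-dimensional subspace $A'\subset N_6$ containing these contractions;
- a linear map $A\to N_6/A'$.

The first condition is open, and it holds for any five dual monomials with all exponents odd. The spaces $N_{\le5}$ and $A'$, together with the graph of the linear map, form a submodule of dimension $56+17+5=78$. Its annihilator is an ideal of colength $78$ supported at the origin, and different choices give different ideals.

Using local coordinates on $\mathcal X$ and moving the support gives a family of dimension
$$5\cdot31+2\cdot11+5\cdot11+3=235>3\cdot78.$$

*Commuting triples* (compare [Gu, HO, NS]). Let $\mathfrak m=(x,y,z)$. Consider the modules with $\mathfrak m^3V=0$ whose layers $\mathfrak m^iV/\mathfrak m^{i+1}V$ have dimensions $7,14,8$. One example is the direct sum of six copies of $k[x,y]/(x^2,y^2)$ and one copy of $k[x,y]/(x^3,xy,y^3)$.

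The flag $(\mathfrak m^iV)$ moves in a variety of dimension $266$. For a fixed flag, the triples form a non-empty open subset of the solutions of $3\cdot56$ equations in $3\cdot266$ unknowns. Adding scalars gives a family of dimension at least
$$266+630+3=899=29^2+2\cdot29.$$
Each member has a single joint eigenvalue, so the family is not contained in the principal component.

In both cases, adding distinct reduced points proves reducibility for all larger $n$.

For part 3, use the family of [Ia72]. Let $d$ be maximal with $\binom{d+3}{3}\le n$. Take the ideals between $\mathfrak m^{d+1}$ and $\mathfrak m^d$ given by subspaces of middle dimension in $\mathfrak m^d/\mathfrak m^{d+1}$, and add reduced points. The resulting family has dimension at least
$$\Big\lfloor\tfrac14\tbinom{d+2}{2}^2\Big\rfloor\sim\frac{(6n)^{4/3}}{16}.$$
Since $6^{4/3}/8>1$, a component of maximal dimension has $2\varepsilon/n-1\ge n^{1/3}$ for large $n$. ∎

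## 7. Proof of Theorem 3

### Non-reducedness

As in §5.3, we may assume $S=\mathbb A^2$. Put $n=n_r$, and fix a flag
$$V=V_0\supset V_1\supset\dots\supset V_r=0,\qquad\operatorname{codim}V_i=n_i.$$
Let $\mathfrak p\subset\operatorname{End}_kV$ be its stabilizer, and let $C(\mathfrak p)$ be the scheme of commuting pairs in $\mathfrak p$. Pairs together with a cyclic vector form a principal bundle over $\mathrm{Hilb}^{\mathbf n}(\mathbb A^2)$ under the unit group of $\mathfrak p$ [BE].

The splitting argument of §5.2 applies to $C(\mathfrak p)$, using bases adapted to the flag, because a chain of submodules also splits by support. Each summand inherits a flag, from which we delete repetitions. It therefore suffices to prove that $\delta(\xi)\ge1$ at every elementary point $\xi$ of every $C(\mathfrak p)$ with $n\ge2$. By (MT) there is no such point when $r=1$, so assume $r\ge2$.

Put $Q_i=V_{i-1}/V_i$ and
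$$\mathfrak h=\operatorname{End}_kV\oplus\bigoplus_{i=1}^r\operatorname{End}_kQ_i.$$
Give $\mathfrak h$ the trace form on the first summand and minus the trace form on the others. The natural map $\mathfrak p\to\mathfrak h$ is injective, with isotropic image of dimension $\frac12\dim\mathfrak h$. This map and its transpose therefore form an exact sequence
$$0\to\mathfrak p\to\mathfrak h\to\mathfrak p^*\to0 .$$

At a point $\eta=(X,Y)\in C(\mathfrak p)$, take Koszul cohomology with respect to the actions of $X$ and $Y$. We obtain an exact sequence
$$H^1(\mathfrak p)\to H^1(\mathfrak h)\to H^1(\mathfrak p^*).$$
Its two maps have equal rank by (K3), so each has rank $\frac12\dim H^1(\mathfrak h)$. The $1$-cocycles for $\mathfrak p$ form $T_\eta C(\mathfrak p)$. By (1), the map
$$T_\eta C(\mathfrak p)\to H(V)\oplus\bigoplus_iH(Q_i)\tag{8}$$
has rank $\operatorname{end}(V)+\sum_i\operatorname{end}(Q_i)$.

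As in §5.1, an elementary point $\xi$ yields an irreducible variety $\Gamma\subset C(\mathfrak p)$ of nilpotent pairs such that
$$\dim\Gamma=\dim_\xi C(\mathfrak p)-2,\qquad\dim T_\eta C(\mathfrak p)\le\dim T_\xi C(\mathfrak p)\quad\text{for }\eta\in\Gamma.$$

Apply Lemma 4 to the families on the $r+1$ non-zero spaces $V,Q_1,\dots,Q_r$. For general $\eta\in\Gamma$, the image of $T_\eta\Gamma$ has codimension at least $r+1$ in the image of (8). Hence
$$\dim T_\eta C(\mathfrak p)\ge\dim\Gamma+r+1,$$
and so $\delta(\xi)\ge r-1\ge1$.

### Existence of a non-smoothable component

Let $x,y$ be local coordinates at a point of $S$, and let $\mathfrak m=(x,y)$. Put
$$\Lambda=k[x,y]/\mathfrak m^6,\qquad L_s=\mathfrak m^{6s}/\mathfrak m^{6s+6}.$$
These have dimensions $21$ and $36s+21$.

The monomials $x^{6i}y^{6(s-i)}$ with $0\le i\le s$ generate a free $\Lambda$-submodule of $L_s$ of rank $s+1$. So the injective $\Lambda$-linear maps $\Lambda^{s+1}\to L_s$ form a non-empty open subset of $L_s^{s+1}$. Two of them have the same image exactly when they differ by an element of $\mathrm{GL}_{s+1}(\Lambda)$.

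The images give a family of ideals $\mathfrak m^{6s+6}\subset I_s\subset\mathfrak m^{6s}$ of dimension
$$(s+1)(36s+21)-21(s+1)^2=15s(s+1).$$
Each of these ideals has colength
$$\binom{6s+7}{2}-21(s+1)=18s(s+1).$$

Any choice of $I_7,I_8,I_9$ is automatically nested, and the colengths are $1008,1296,1620$. These chains form a family of dimension
$$840+1080+1350=3270>2\cdot1620.$$
So $\mathrm{Hilb}^{(1008,1296,1620)}(S)$ has a non-smoothable component.

For the other $\mathbf n$ in the theorem, extend the chain by repeating its last term. Then add distinct reduced points, each to a final segment of the chain, until the lengths equal $\mathbf n$. Each point increases both the dimension of the family and $2n_r$ by two, so the strict inequality persists. ∎

**Remark.** The proof of Theorem 1 does not identify any non-smoothable component of $\mathrm{Hilb}^n(\mathbb A^3)$. It also leaves open the smallest $n$ for which this scheme is non-reduced.
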